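\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}
\newcommand{\db}{\bar\partial}
\def\bC{\mathbb C}
\def\bD{\mathbb D}
\def\bH{\mathbb H}
\def\bT{\mathbb T}
\def\cB{\mathcal B}
\def\cD{\mathcal D}
\def\cR{\mathcal R}

\begin{document}

\title{Weil--Petersson shapes and rational lemniscates}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A basic task in the mathematical study of vision is to describe a ``shape'', that is, a Jordan curve in the plane, by a short list of numbers, and to know how long the list has to be. One needs for this a distance between shapes and a supply of shapes that depend on finitely many parameters. Conformal mapping provides both.

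Let $\Gamma\subset\bC$ be a Jordan curve with interior $\Omega_-$ and exterior $\Omega_+\subset\hat\bC$. Let $\Phi_-\colon\bD\to\Omega_-$ and $\Phi_+\colon\hat\bC\setminus\overline\bD\to\Omega_+$ be conformal maps, with $\Phi_+(\infty)=\infty$. The homeomorphism $k:=\Phi_+^{-1}\circ\Phi_-$ of the unit circle $\bT$ is the {\it fingerprint} of $\Gamma$. Building on work of Kirillov \cite{Ki}, Sharon and Mumford \cite{SM} compared smooth shapes by means of the Weil--Petersson metric on their fingerprints. The completion of their space consists of the {\it Weil--Petersson curves}, those for which $\log\Phi_-'$ has finite Dirichlet integral \cite{Cu,TT}. These curves have many other descriptions (cf.\ \cite{Sh,Bi2}). In particular, they are the curves of finite {\it Loewner energy} $I(\Gamma)$, a M\"obius invariant which vanishes only on circles and is a K\"ahler potential for the metric \cite{TT,Wa}.

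As for the parameters, Ebenfelt, Khavinson and Shapiro \cite{EKS} proposed to use lemniscates as coordinates in the space of shapes. By a {\it rational lemniscate} of degree $n$ we shall always mean a Jordan curve which is the whole level set $\{|R|=1\}$ of a rational function $R$ of degree $n$. The following theorem was proved in \cite{EKS} for polynomials, where $A(z)=z^n$. The general case was conjectured there and proved by Younsi \cite{Yo}.

\begin{theorem}\label{t:known}
The fingerprints of the rational lemniscates of degree $n$ are precisely the homeomorphisms $h$ of $\bT$ that satisfy $A\circ h=B$ for some Blaschke products $A$ and $B$ of degree $n$.
\end{theorem}

Whether these are good coordinates depends on the degree that a given shape requires. Density is known in several forms: Hilbert's lemniscate theorem, the $C^1$-approximation of fingerprints in \cite{EKS}, and the theorem of Bishop, Eremenko and Lazebnik \cite{BEL}. For polynomials, rates in Hilbert's theorem were obtained by Andrievskii \cite{An} and Kosukhin \cite{Ko}. We know of no earlier result that characterizes a class of shapes by its rate of approximation by rational lemniscates. For {\it functions}, the model is the theorem of Peller, Semmes and Pekarskii (see \cite[Ch.\ 6]{Pe}, \cite{Se,Pek}): the distances in $BMO$ from an analytic function to the rational functions of degree $n$ are $p$-summable if and only if the function belongs to the Besov space $\cB_p$.

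In this paper we prove the corresponding nonlinear theorem for shapes. Let $d_n(\Gamma)$ be the Teichm\"uller distance from $\Gamma$ to the rational lemniscates of degree at most $n$. We show (Theorems \ref{t:direct} and \ref{t:inverse}) that for every Jordan curve and every $0<p<\infty$,
$$
\sum_{n=1}^\infty d_n(\Gamma)^p<\infty\quad\Longleftrightarrow\quad \log\Phi_-'\in\cB_p .
$$
The case $p=2$ joins the two approaches above: {\it the Weil--Petersson curves are exactly the shapes whose distances to the rational lemniscates are square summable}. Moreover, the Loewner energy measures the number of parameters that a shape requires:
$$
c\sum_{n=1}^\infty\min(1,d_n(\Gamma))^2\le I(\Gamma)\le C\sum_{n=1}^\infty d_n(\Gamma)^2 .
$$
Here $C$ depends on the quasicircle constant of $\Gamma$, but $c>0$ is absolute. Thus degree $1+O(I(\Gamma)/\eps^2)$ gives accuracy $\eps$ for all shapes, however elongated or pinched. It is essential to allow poles. A smooth shape of length $\ell$ with no features smaller than $1$ needs rational degree $O(\ell/\eps)$, but it may need polynomial degree exponential in $\ell$ (Theorem \ref{t:crowd}).

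The linear theory of Hankel operators is not available here. We work instead with the equation $A\circ h=B$ and with quasiregular maps. The main borrowed tools are Carleson's contours \cite{Ca} and a variant of P. Jones's explicit solution of the $\db$-equation \cite{JP}. Measuring smoothness by $\db$-extensions, both for conformal maps and in rational approximation, is an idea of Dyn'kin \cite{Dy1,Dy2}. Quasiregular interpolation with Blaschke products was used for a different purpose by Bishop \cite{Bi1}.

In Section \ref{s:direct} we construct the approximating lemniscates. In Section \ref{s:inverse} we prove an inequality of Bernstein type for their fingerprints and deduce the converse. Section \ref{s:remarks} contains the comparison with polynomials and some remarks.

\section{Approximation of shapes by lemniscates}\label{s:direct}

We write $\mu_f=\db f/\partial f$, and $K(f)$ for the maximal dilatation of $f$. For the standard facts on quasiconformal and quasiregular maps we refer to \cite{AIM}. Put
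$$
\delta_n=\delta_n(\Gamma):=\inf\log K(T),
$$
where $T$ ranges over the quasiconformal homeomorphisms of $\hat\bC$ that map $\Gamma$ onto a rational lemniscate of degree at most $n$. The Teichm\"uller distance $d_n=d_n(\Gamma)$ is the same infimum taken over those $T$ that are conformal in $\Omega_+$. Thus $\delta_n\le d_n$. Both sequences are nonincreasing, and they are finite exactly when $\Gamma$ is a quasicircle. We shall prove the direct estimates for $d_n$ and the converse ones for $\delta_n$, so that all the results hold for both.

Let $\cR_n$ denote the set of fingerprints in Theorem \ref{t:known} of degree at most $n$. If $\psi$ is a quasiconformal self-map of $\bD$, then
\begin{equation}\label{e:dn}
k=h\circ\psi\ \text{ on }\bT,\quad h\in\cR_n\qquad\Longrightarrow\qquad d_n\le\log K(\psi).
\end{equation}
Indeed, let $\tilde\Phi_\pm$ be the Riemann maps of the lemniscate with fingerprint $h$. Take $T=\tilde\Phi_+\circ\Phi_+^{-1}$ in $\Omega_+$ and $T=\tilde\Phi_-\circ\psi\circ\Phi_-^{-1}$ in $\Omega_-$.

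We use the hyperbolic metric $2|dz|/(1-|z|^2)$, with distance $\rho$, area $\sigma$ and open disks $\Delta(z,r)$. Gradients $|\nabla u|$ and Lipschitz constants of functions on $\bD$ refer to this metric. Euclidean area is $dxdy$. An analytic function $b$ belongs to $\cB_p$ if $(1-|z|)^mb^{(m)}\in L^p(\sigma)$ for one, and then for every, integer $m>1/p$. These spaces increase with $p$, and $(1-|z|)b'(z)\to0$ at $\bT$ for $b\in\cB_p$ (see \cite[Ch.\ 6]{Zh}). Put
$$
\gamma_m(z):=(1-|z|)^m\,\big|\Phi_-^{(m+1)}(z)/\Phi_-'(z)\big| .
$$
For $b=\log\Phi_-'$, the quotient $\Phi_-^{(m+1)}/\Phi_-'$ is a polynomial in $b',\ldots,b^{(m)}$, homogeneous of weight $m$, and $b^{(m)}$ is such a polynomial in the quotients. H\"older's inequality therefore gives
\begin{equation}\label{e:gamma}
\log\Phi_-'\in\cB_p\quad\Longleftrightarrow\quad\gamma_m\in L^s(\sigma)\ \text{ whenever }s\ge p,\ ms>1 .
\end{equation}

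Finally, let $\Gamma$ be a Weil--Petersson curve. Send one of its points to $\infty$ by a M\"obius map, and let $\varphi_\pm$ map the upper half-plane $\bH$ conformally onto the two sides, fixing $\infty$. By \cite[Theorem 1.2]{Wa},
\begin{equation}\label{e:energy}
I(\Gamma)=\frac1\pi\int_\bH\Big(\big|\varphi_-''/\varphi_-'\big|^2+\big|\varphi_+''/\varphi_+'\big|^2\Big)\,dxdy .
\end{equation}

There are two questions to be settled.
\begin{enumerate}
\item[(I)] How fast does $d_n$ tend to zero for a shape of given regularity?
\item[(II)] Can the regularity be recovered from the rate?
\end{enumerate}
The answer to (I) is as follows.

\begin{theorem}\label{t:direct}
Let $\Gamma$ be a Jordan curve.

\smallskip\noindent
{\rm (i)} If $0<p<\infty$ and $\log\Phi_-'\in\cB_p$, then $\sum d_n^p<\infty$.

\smallskip\noindent
{\rm (ii)} We have $\sum\min(1,d_n)^2\le C\,I(\Gamma)$, where $C$ is an absolute constant.
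\end{theorem}

Fix a maximal $1$-separated set $\Lambda$ in $(\bD,\rho)$. The disks $\Delta_a:=\Delta(a,1)$, $a\in\Lambda$, cover $\bD$. The {\it size} of a set is the number of these disks that it meets. A $K$-quasiconformal self-map $g$ of $\bD$ and its inverse satisfy
$$
\rho(g(z),g(w))\le C(K)\max\big(\rho(z,w),\rho(z,w)^{1/K}\big).
$$
Hence the size of a set grows by at most a bounded factor when we apply $g$, or pass to a neighborhood of bounded radius. We need two facts about Blaschke products.

\begin{proposition}\label{p:level}
Let $B$ be a Blaschke product with zeros $\zeta_1,\ldots,\zeta_n$. For $\tau<1$, the set $\{|B|\le\tau\}$ has size at most $C(\tau)n$. If the zeros are $c$-separated, then
$$
\sum_{j=1}^n\log(1+U(\zeta_j))\le C(c)\,n,\qquad U(\zeta):=\sum_{i=1}^n\frac{(1-|\zeta_i|^2)(1-|\zeta|^2)}{|1-\bar\zeta_i\zeta|^2}.
$$
\end{proposition}

\begin{proof}
The function $v=\min(t,\log1/|B|)$ vanishes on $\bT$ and has Dirichlet integral $2\pi nt$. Hardy's inequality $\int v^2d\sigma\le4\int|\nabla v|^2d\sigma$ gives
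$$
\sigma\{|B|\le e^{-t}\}\le8\pi n/t .
$$
If $\Delta_a$ meets $\{|B|\le\tau\}$, then $|B|\le\tau'(\tau)<1$ on $\Delta_a$ by Schwarz's lemma, and the first claim follows. Next, $U\le2\log1/|B|$, and $\log U$ is Lipschitz with an absolute constant. Hence $U(\zeta_j)>t$ for at most $Cn/t$ indices $j$, which gives the second claim.
\end{proof}

The second fact allows us to cut off a function without coming near the critical points of a Blaschke product.

\begin{proposition}\label{p:wall}
Let $A_0$ be a Blaschke product of degree $n\ge1$. There are a Blaschke product $A$ of degree at most $Cn$ divisible by $A_0$, a compact set $\Sigma\subset\bD$, and a compactly supported $C$-Lipschitz function $\chi\colon\bD\to[0,1]$ with the following properties:

\smallskip\noindent
{\rm (i)} $\chi=1$ on $\{|A_0|\le c\}$, and $\chi$ is locally constant off $\Sigma$.

\smallskip\noindent
{\rm (ii)} $|\nabla A|\ge c$ on $\Sigma$.

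\smallskip\noindent
Here $c$ and $C$ are positive absolute constants.
\end{proposition}

\begin{proof}
By Carleson's construction (\cite{Ca}, cf.\ \cite[Ch.\ VIII, Sec.\ 5]{Ga}), there is an open set $O$ with rectifiable boundary such that
$$
\{|A_0|<2s\}\subset O\subset\{|A_0|<1/2\}
$$
and arc length on $\partial O$ is a Carleson measure. Its Carleson norm and $s\in(0,1/4)$ are controlled by absolute constants. Let $v(w)$ be the proportion of the hyperbolic area of $\Delta(w,s)$ that lies in $O$. Then $v$ is $C$-Lipschitz. Since $|\nabla A_0|\le1/2$, we have $v=1$ where $|A_0|\le s$ and $v=0$ where $|A_0|\ge3/4$.

Put $W=\{1/4\le v\le3/4\}$, and let $\{w_i\}$ be a maximal $1$-separated subset of $W$. It has at most $Cn$ points by Proposition \ref{p:level}. By the relative isoperimetric inequality, $\partial O$ has length at least $c(1-|w_i|)$ in each of the disjoint disks $\Delta(w_i,s)$. Thus $\{w_i\}$ is separated and satisfies Carleson's condition. The Blaschke product $A_1$ with these zeros therefore has $|\nabla A_1(w_i)|\ge c$ (see \cite[Ch.\ VII, Theorem 1.1]{Ga}). Put $A=A_0A_1$. Then $|\nabla A(w_i)|\ge cs$.

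Choose an absolute $s_1>0$ such that $v(w)=1/2$ implies $|v-1/2|<1/4$ on $\Delta(w,s_1)$. Move such a point $w$ to $0$ by an automorphism of $\bD$. Then $A$ belongs to the family of analytic functions that are bounded by $1$ and have gradient at least $cs$ somewhere in $\overline{\Delta(0,1)}$. This family is compact and contains no constants. Hence there is an absolute $c_0>0$ such that $|\nabla A|\ge c_0$ on the whole circle $\partial\Delta(w,t)$, for a set of $t\in(0,s_1)$ of measure at least $s_1/2$.

Let $\Sigma=W\cap\{|\nabla A|\ge c_0\}$. We have shown that every rectifiable path from $\{v\le1/4\}$ to $\{v\ge3/4\}$ has hyperbolic length at least $s_1/2$ in $\Sigma$. Let $l(w)$ be the infimum of the length spent in $\Sigma$ by paths from $\{v\le1/4\}$ to $w$. Then $\chi=\min(1,2l/s_1)$ has the required properties.
\end{proof}

We come to the main construction. Let $Z\subset\bD$ be compact. Let $f\colon\bD\setminus Z\to\bD$ be an orientation preserving $C^1$ map with continuous boundary values $k$ on $\bT$, whose differential changes hyperbolic lengths by factors between $1/L$ and $L$. We do not assume that $f$ is injective. Put
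$$
m_a:=1\ \text{ if }\rho(a,Z)<3,\qquad m_a:=\sup_{\Delta_a}|\mu_f|\ \text{ otherwise}.
$$

\begin{theorem}\label{t:constr}
There are $\eps_0>0$ and $C$, depending only on $L$, such that for $0<\eps\le\eps_0$,
$$
d_n\le C\eps\qquad\text{whenever}\qquad n>C\sum_{m_a>\eps}\log\frac{e\,m_a}\eps .
$$
Consequently, for every $p>0$,
\begin{equation}\label{e:lp}
\sum_n\min(1,d_n)^p\le C(L,p)\sum_a m_a^p .
\end{equation}
\end{theorem}

\begin{proof}
The first assertion bounds the number of $n$ with $d_n>C\eps$. Integrating this bound against $\eps^{p-1}d\eps$ gives \eqref{e:lp}.

To prove the first assertion, we shall find a Blaschke product $A$ of the stated degree and a quasiregular function $F$ on $\bD$ such that
\begin{equation}\label{e:goal}
|\mu_F|\le C\eps,\qquad F=A\circ f\ \text{ near }\bT .
\end{equation}
This suffices. By Sto\"\i low's theorem, $F=B\circ\psi$ with $B$ analytic and $\psi$ a quasiconformal self-map of $\bD$ with $|\mu_\psi|\le C\eps$. Since $|F|\to1$ at $\bT$, the function $B$ is a finite Blaschke product. On $\bT$ we have $A\circ k\circ\psi^{-1}=B$, and \eqref{e:dn} applies.

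If no $m_a$ exceeds $\eps$, then $Z$ is empty and we take $A(z)=z$, $F=f$. Otherwise let $a_1,\ldots,a_N$ be the points with $m_a>\eps$; we may assume that there are finitely many. Write $m_j=m_{a_j}$ and $V=\bigcup\Delta_{a_j}$. The set $V$ contains the $2$-neighborhood of $Z$. Partition it into measurable sets $V_j\subset\Delta_{a_j}$. Let $g$ be a quasiconformal self-map of $\bD$ with $\mu_g=0$ on $V$ and $\mu_g=\mu_f$ off $V$, so that $|\mu_g|\le\eps$. The points $\zeta_j=g(a_j)$ are $c$-separated, and we number them so that $|\zeta_j|$ is nondecreasing. With $U$ as in Proposition \ref{p:level}, put
$$
N_j=\Big\lceil C_1\Big(\log\frac{e\,m_j}\eps+\log(1+U(\zeta_j))\Big)\Big\rceil,
$$
where $C_1=C_1(L)$ is large. By that proposition, $\sum N_j\le C\sum\log(em_j/\eps)$.

\smallskip
{\it The choice of $A$.} Cover $V_j':=V_j\cap\{\rho(\cdot,Z)\ge1\}$ by a bounded number of disks $\Delta(z,1/2)$ with $z\in V_j'$. Each is mapped by $f$ into $\Delta(f(z),L/2)$. Let $A_0$ have a zero of order $N_j$ at each of these points $f(z)$, for every $j$. Let $A$, $\Sigma$, $\chi$ be given by Proposition \ref{p:wall}. Then $\deg A\le C\sum N_j$. By Schwarz's lemma and Cauchy's estimate,
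\begin{equation}\label{e:small}
|A_0|+|A|+|\nabla A|\le Ce^{-cN_j}\quad\text{on the $L$-neighborhood of }f(V_j').
\end{equation}

\smallskip
{\it The $\db$-equation.} Let $\theta\colon\bD\to[0,1]$ be $1$-Lipschitz, with $\theta=0$ where $\rho(\cdot,Z)\le1$ and $\theta=1$ where $\rho(\cdot,Z)\ge2$. Then $E=\theta\cdot(A\circ f)$ is defined on all of $\bD$. Off $V$ it satisfies the same Beltrami equation as $g$. Hence
$$
\db(E\circ g^{-1})=\sum_j\omega_j,
$$
where $\omega_j$ vanishes off $g(V_j)$. Now $g$ is conformal on $V$, and $m_j=1$ unless $\theta\equiv1$ on $\Delta_{a_j}$. So \eqref{e:small} and the conformal invariance of the $L^2$-norm of $\db E$ give $\|\omega_j\|_{L^2}\le Cm_je^{-cN_j}$. Since $g(V_j)\subset\Delta(\zeta_j,C)$, we get
\begin{equation}\label{e:mass}
\int|\omega_j|\,dxdy\le C(1-|\zeta_j|)\,m_je^{-cN_j}.
\end{equation}
Adapting Jones's formula, define the zero-free analytic functions
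$$
P_j(\zeta)=\Big(\frac{1-|\zeta_j|^2}{1-\bar\zeta_j\zeta}\Big)^2\big(1+H_j(\zeta)-i\im H_j(\zeta_j)\big)^{-2},
$$
where
$$
H_j(\zeta)=\sum_{l\ge j}(1-|\zeta_l|^2)\frac{1+\bar\zeta_l\zeta}{1-\bar\zeta_l\zeta}.
$$
With $y_l=(1-|\zeta_l|^2)^2/|1-\bar\zeta_l\zeta|^2$, we have $\re H_j(\zeta)\ge\sum_{l\ge j}y_l$. Therefore
$$
\sum_j|P_j(\zeta)|\le\sum_j\frac{y_j}{(1+\sum_{l\ge j}y_l)^2}\le\int_0^\infty\frac{dt}{(1+t)^2}=1 .
$$
Our numbering gives $\re H_j(\zeta_j)\le2U(\zeta_j)$. As $H_j$ has positive real part, it follows that $|P_j|\ge c(1+U(\zeta_j))^{-2}$ on $g(V_j)$. The function
$$
u(\zeta)=\frac1\pi\sum_jP_j(\zeta)\int\frac{\omega_j(z)}{P_j(z)(\zeta-z)}\,dxdy
$$
satisfies $\db u=\sum\omega_j$, so $E\circ g^{-1}-u$ is analytic in $\bD$. If $\rho(g^{-1}(\zeta),V)\ge1/2$, then $|\zeta-z|\ge c(1-|\zeta_j|)$ for $z\in g(V_j)$. By \eqref{e:mass} and the choice of $N_j$,
\begin{equation}\label{e:u}
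|u\circ g|\le C\max_jm_je^{-cN_j}(1+U(\zeta_j))^2\le\eps\qquad\text{where }\rho(\cdot,V)\ge1/2 .
\end{equation}

\smallskip
{\it The gluing.} Let $V^+$ be the open $1$-neighborhood of $V$. A point of $V^+\setminus V$ is at distance at least $2$ from $Z$, so it is joined to some $V_j'$ by a segment of length less than $1$ in the domain of $f$. Hence, for large $C_1$, \eqref{e:small} gives $\chi\circ f=1$ on $V^+\cap\{\rho(\cdot,Z)>1\}$. We may thus define $X=1$ on $V^+$ and $X=\chi\circ f$ where $\rho(\cdot,Z)>1$. Put
$$
F=E-X\cdot(u\circ g).
$$
Since $\chi$ has compact support, $F=A\circ f$ near $\bT$. On $V^+$ the function $F$ is an analytic function of $g$, so $|\mu_F|\le\eps$ there.

Let $z_0\notin V^+$. By lifting geodesic rays we obtain a right inverse $\phi\colon\Delta(f(z_0),1/(2L))\to\Delta(z_0,1/2)$ of $f$ with $\phi(f(z_0))=z_0$. On $\Delta(z_0,1/2)$ we have $\mu_g=\mu_f$. Hence $u_1=u\circ g\circ\phi$ is analytic, and $|u_1|\le\eps$ by \eqref{e:u}. Thus $|\nabla u_1|\le C\eps$ near $f(z_0)$, and there
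$$
F\circ\phi=A-\chi u_1 .
$$
Off $\Sigma$ this function is analytic. Almost everywhere on $\Sigma$ we have $|\nabla A|\ge c$ and $|\nabla(\chi u_1)|\le C\eps$. Hence $|\mu_{F\circ\phi}|\le C\eps$ near $f(z_0)$, if $\eps_0$ is small. Since $|\mu_f|\le\eps$ near $z_0$, this proves \eqref{e:goal}.
\end{proof}

In the applications, $f$ comes from a reflection. Suppose that $\Phi^*\colon\bD\setminus Z\to\Omega_+$ is an orientation reversing $C^1$ map with the same boundary values as $\Phi_-$, and that it changes hyperbolic lengths by factors between $1/L$ and $L$. Then $f=1/\overline{\Phi_+^{-1}\circ\Phi^*}$ is admissible, and $|\mu_f|=|\partial\Phi^*/\db\Phi^*|$. Recall that the hyperbolic density of $\Omega_\pm$ is comparable to $1/\dist(\cdot,\Gamma)$, with absolute constants, wherever this distance does not exceed the diameter of $\Gamma$.

\begin{proof}[Proof of Theorem $\ref{t:direct}$]
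(i) Every $\gamma_j$ tends to zero at $\bT$. By a theorem of Becker and Pommerenke \cite{BP}, a conformal map onto a Jordan domain with $\gamma_1\to0$ has a quasiconformal extension $\tilde\Phi$ to $\hat\bC$. In particular, $d_1<\infty$. Fix $m>1/p$, write $z^*=1/\bar z$, and put
$$
\Phi^*(z)=\sum_{j=0}^m\Phi_-^{(j)}(z)\frac{(z^*-z)^j}{j!}.
$$
Then $\partial\Phi^*=\Phi_-^{(m+1)}(z)(z^*-z)^m/m!$, while $|\db\Phi^*|=(1+o(1))|\Phi_-'|$ as $|z|\to1$. For $z=|z|e^{i\vartheta}$, consider the rescaled maps
\begin{equation}\label{e:blow}
w\mapsto\frac{\tilde\Phi(z+(1-|z|)e^{i\vartheta}w)-\Phi_-(z)}{(1-|z|)e^{i\vartheta}\Phi_-'(z)}.
\end{equation}
Their limits as $|z|\to1$ are quasiconformal maps of $\bC$ equal to the identity on $\{\re w<1\}$, so they preserve $\{\re w>1\}$. In this scaling $\Phi^*(z)$ tends to $2$. Hence, outside a large closed disk $Z\subset\bD$, the point $\Phi^*(z)$ lies in $\Omega_+$ at a distance from $\Gamma$ comparable to $(1-|z|)|\Phi_-'(z)|$. So $\Phi^*$ is a reflection as above, with $|\mu_f|\le C\gamma_m$. By \eqref{e:gamma} and the subharmonicity of $|\Phi_-^{(m+1)}/\Phi_-'|^p$, we have $\sum m_a^p<\infty$. Now apply \eqref{e:lp}.

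\smallskip
(ii) Assume that $I=I(\Gamma)<\infty$. We use the setting of \eqref{e:energy}, with $\bH$ as the model of the hyperbolic plane. Put
$$
\beta_\pm(z)=\im z\,|\varphi_\pm''(z)/\varphi_\pm'(z)|,\qquad r_\pm(z)=\im z\,|\varphi_\pm'(z)| .
$$
By Koebe's theorem, $r_\pm/2\le\dist(\varphi_\pm,\Gamma)\le2r_\pm$. By subharmonicity,
\begin{equation}\label{e:beta}
\sum_a\sup_{\Delta_a}\beta_\pm^2\le CI .
\end{equation}
Let $\eta$ be a small absolute constant. Call $z$ {\it flat} for $\varphi_\pm$ if $\beta_\pm\le\eta$ on $\Delta(z,1/\eta)$. By \eqref{e:beta}, the set $Y_\pm$ of points that are not flat has size at most $CI$. Put
$$
\Phi^*(z)=\varphi_-(z)+\varphi_-'(z)(\bar z-z).
$$
Call $z$ {\it good} if $z\notin Y_-$ and the Euclidean disk of radius $r_-(z)/2$ about $\Phi^*(z)$ lies in $\Omega_+$. We claim that the points which are not good form a set of size at most $CI$.

Let $z\notin Y_-$ be such a point. Normalize by affine maps so that $z=\varphi_-(z)=i$ and $\varphi_-'(z)=1$; then $\Phi^*(z)=-i$. As $\eta\to0$, flatness forces $\varphi_-$ to tend to the identity locally uniformly. Thus $\Gamma$ passes close to $0$. Since $\Omega_+$ is connected and unbounded, it contains an arc $J\subset\{|y|\le1/10\}$ of diameter at least $1/20$.

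For $y\in J$, start at $w=\varphi_+^{-1}(y)$, where $r_+<1$, and move $w$ vertically upwards. As long as $w$ stays flat, we have $d\log r_+/d\log\im w\ge1-\eta$, and so
\begin{equation}\label{e:ray}
|\varphi_+(w)-y|\le r_+(w)/(1-\eta).
\end{equation}
Suppose that $w$ stays flat until $r_+(w)=1$. Then, as $\eta\to0$, the domain $\Omega_+$ contains larger and larger compact parts of a half-plane in which $\varphi_+(w)$ lies at distance $1$ from the boundary. Any limit of these half-planes is disjoint from $\bH$, and by \eqref{e:ray} its closure meets $\{|y|\le1/10\}$. It therefore contains $\{\im y<-1/10\}$. For small $\eta$ this would make $z$ good. Hence $w$ reaches $\overline{Y}_+$ while $r_+(w)\le1$.

By \eqref{e:ray}, the arc $J$ is thus covered by Euclidean disks with centers $\varphi_+(b)$ and radii $Cr_+(b)$, where $\Delta_b$ meets $Y_+$ and $r_+(b)\le C$. Undoing the normalization, we obtain
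$$
\sum_b\frac{r_+(b)}{r_-(z)}\ge c,
$$
summed over those $b\in\Lambda$ for which $\Delta_b$ meets $Y_+$ and
$$
r_+(b)+|\varphi_+(b)-\varphi_-(z)|\le Cr_-(z).
$$
Add these inequalities over a $1$-separated set of points $z$. By Koebe's theorem the Euclidean disks of radius $cr_-(z)$ about the points $\varphi_-(z)$ are disjoint. So a given $b$ occurs for only boundedly many $z$ in each dyadic range of $r_-(z)$, and its total contribution is bounded. The number of points $z$ is therefore at most $C$ times the size of $Y_+$. This proves the claim.

Let $Z$ be the closure of the set of points that are not good. It is compact. Off $Z$ we have $|\db\Phi^*|=|\varphi_-'|$, $|\partial\Phi^*|=2\beta_-|\varphi_-'|$, and
$$
|\Phi^*-\varphi_-|=2r_-,\qquad r_-/2\le\dist(\Phi^*,\Gamma)\le4r_- .
$$
It follows that $\Phi^*$ has the same boundary values as $\varphi_-$, also at $\infty$, and that it is a reflection with an absolute constant $L$. By the claim and \eqref{e:beta}, $\sum m_a^2\le CI$. Now \eqref{e:lp} completes the proof.
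\end{proof}

\section{Regularity from the rate of approximation}\label{s:inverse}

We now answer question (II).

\begin{theorem}\label{t:inverse}
Let $\Gamma$ be a Jordan curve.

\smallskip\noindent
{\rm (i)} If $0<p<\infty$ and $\sum\delta_n^p<\infty$, then $\log\Phi_-'\in\cB_p$.

\smallskip\noindent
{\rm (ii)} We have $I(\Gamma)\le C\sum\delta_n^2$, where $C$ depends only on an upper bound for $\delta_1$.
\end{theorem}

In this section, an {\it extension} of a circle homeomorphism is a quasiconformal self-map $f$ of $\bD$ with those boundary values. We put
$$
m_a(f):=\|\mu_f\|_{L^\infty(\Delta_a)},\qquad M_q(f):=\sum_am_a(f)^q .
$$
We shall use the following properties of the Douady--Earle extension \cite{DE}. It commutes with automorphisms of $\bD$ on both sides. It depends continuously on the boundary map, together with its derivatives on compact sets. If the boundary map has a $K$-quasiconformal extension, then the Douady--Earle extension has dilatation bounded in terms of $K$, and at most $1+C(K-1)$ for $K$ near $1$.

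The heart of the proof is the following analogue of Bernstein's inequality. It says that the uniformly small part of the dilatation of a fingerprint of degree $n$ costs no more than if it lived on $O(n)$ hyperbolic disks.

\begin{proposition}\label{p:bern}
Let $K\ge1$ and $q>0$. There are $\eps_0>0$ and $C$, depending only on $K$ and $q$, with the following properties. Let $h\in\cR_n$ have a $K$-quasiconformal extension $f$.

\smallskip\noindent
{\rm (i)} If $m_a(f)\le\eps+x_a$ for all $a$, where $0<\eps\le\eps_0$ and $x_a\ge0$, then $h$ has an extension $\tilde f$ with
$$
K(\tilde f)\le(1+C\eps)K(f),\qquad M_q(\tilde f)\le C\Big(n\eps^q+\sum_ax_a^q\Big).
$$

\smallskip\noindent
{\rm (ii)} In any case, $h$ has an extension $\tilde f$ with $K(\tilde f)\le C$ and $M_q(\tilde f)\le C(n-1)$.
\end{proposition}

\begin{proof}
Let $A\circ h=B$. We begin with some observations that hold for any extension $f$, with constants depending on its dilatation. Put $F=A\circ f$ and
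$$
D_B(z)=\frac{(1-|z|^2)|B'(z)|}{1-|B(z)|^2}\le1 .
$$
The hyperbolic Laplacian of $\log D_B$ is $D_B^2-1$, plus a mass $2\pi$ at each of the critical points, counted with multiplicity. Also $\log D_B$ vanishes to second order on $\bT$. Hence
$$
\int(1-D_B^2)\,d\sigma=2\pi(\deg B-1).
$$
By the Schwarz--Pick lemma for derivatives \cite{Be}, the values of $1-D_B$ at points a bounded distance apart are comparable. The same holds for $A$. Therefore the set
$$
Y_\eta=\{z\colon D_B(z)<1-\eta\ \text{ or }\ D_A(f(z))<1-\eta\}
$$
has size at most $Cn/\eta$. Call the disks $\Delta_a$ that meet $Y_\eta$ {\it exceptional}.

If $D_A(w)\ge1-\eta$, then by normal families $A$ is close to a hyperbolic isometry on a disk about $w$, whose radius tends to infinity as $\eta\to0$. Moreover $f$ is a quasi-isometry. In the hyperbolic plane, a path which is a quasigeodesic on all subintervals of a sufficiently large fixed length is a quasigeodesic \cite[Ch.\ 3]{CDP}. So there is $\eta_0>0$ such that, for $\eta\le\eta_0$,
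\begin{equation}\label{e:qg}
\rho(F(z),F(z'))\ge c\rho(z,z')-C\quad\text{if the geodesic segment $[z,z']$ avoids }Y_\eta .
\end{equation}
Let $\nu(\xi)$ be the number of exceptional disks that meet the radius ending at $\xi\in\bT$. If a Blaschke product $\Theta$ vanishes at the centers of all exceptional disks, then
\begin{equation}\label{e:nu}
\int_\bT\nu(\xi)\,|d\xi|\le C\sum_{\Theta(a)=0}(1-|a|)\le C\log\frac1{|\Theta(0)|}.
\end{equation}
Nothing here depends on the choice of $\Lambda$, so we are free to move any point to the origin.

\smallskip
(i) We may assume that $\sum x_a^q<\infty$. Let $V$ be the union of the disks $\Delta_a$ with $x_a>\eps$. Factor $f=f_2\circ f_1$, where $\mu_{f_1}=\mu_f$ on $V$ and $\mu_{f_1}=0$ elsewhere. Then $|\mu_{f_2}|\le2\eps$. Replace $f_2$ by the Douady--Earle extension of its boundary values. This multiplies $K(f)$ by at most $1+C\eps$, and the new $f$ satisfies $m_a(f)\le C\eps+x_a$. We apply the preceding observations to this $f$, with a fixed small $\eta$.

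Let $\Theta$ have a zero at the center of each exceptional disk, and a zero of order $\lceil C\log(ex_a/\eps)\rceil$ at each $a$ with $x_a>\eps$. Then
\begin{equation}\label{e:Theta}
|\Theta\,\mu_f|\le C\eps,\qquad \deg\Theta\le C\Big(n+\sum_a(x_a/\eps)^q\Big).
\end{equation}
The set $G=\{|\Theta|>\tanh2\}$ is at distance at least $3$ from $V\cup Y_\eta$. We claim that
\begin{equation}\label{e:close}
\rho(F(z),B(z))\le C\eps\qquad\text{for }z\in G .
\end{equation}

Move $z$ to $0$, and compose $A$ and $B$ with one automorphism so that $F(0)=0$. The function $\Theta\cdot(F-B)$ vanishes on $\bT$. The Cauchy--Green formula and \eqref{e:Theta} give
$$
|\Theta(0)B(0)|\le\frac1\pi\int_\bD\frac{|\Theta\,\db F|}{|z|}\,dxdy\le C\eps\int_\bD\frac{|\partial F|}{|z|}\,dxdy .
$$
We must bound the last integral independently of $n$. On $\{|z|<1/2\}$ this follows from the higher integrability of the derivatives of the bounded quasiregular map $F$. For the rest, note that $F(\Delta(a,2))$ has bounded hyperbolic diameter. So Caccioppoli's inequality gives
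$$
\int_{\Delta_a}|\partial F|\,dxdy\le C(1-|a|)(1-|F(a)|).
$$
Summing over $a$, we get
$$
\int_\bD|\partial F|\,dxdy\le C\int_\bT\int_0^\infty\exp\big(-\rho(0,F(\xi\tanh\tfrac t2))\big)\,dt\,|d\xi| .
$$
Each exceptional disk on the radius contributes at most $2$ to the inner integral. There remain at most $\nu(\xi)+1$ segments. On each of them, by \eqref{e:qg}, the set where $\rho(0,F)\le j$ has length at most $C(j+1)$, so each contributes at most $C$. Now \eqref{e:nu} bounds the double integral, and \eqref{e:close} follows.

For $z\in G$, the map $A$ is univalent and close to an isometry on $\Delta(f(z),1)$. By \eqref{e:close}, this disk contains exactly one point $\phi(z)$ with $A(\phi(z))=B(z)$. The function $\phi$ is analytic in $G$, and $\rho(\phi,f)\le C\eps$. Fix $\tau_1<\tau_2<1$ such that $G$ contains the $1$-neighborhood of $\{|\Theta|\ge\tau_1\}$. Let $\chi$ be a Lipschitz function of $|\Theta|$ with values in $[0,1]$, equal to $0$ for $|\Theta|\le\tau_1$ and to $1$ for $|\Theta|\ge\tau_2$. Put
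$$
\tilde f=f+\chi\cdot(\phi-f).
$$

Consider a point with $|\Theta|\ge\tau_1$, and normalize so that it and its images under $f_1$ and $f$ are $0$. The map $f_1$ is conformal on $\Delta(0,3)$, with $|f_1'(0)|$ bounded above and below. As $\eps\to0$, the map $f_2$ approaches a rotation in $C^1$ on compact sets. Thus, near $0$, the map $f$ is $C^1$-close to an analytic function, which in turn is uniformly close to $\phi$. Returning to the original coordinates, we conclude that on $\{|\Theta|\ge\tau_1\}$, for small $\eps_0$,
$$
|\partial f-\phi'|\le|\phi'|/4,\qquad |\phi'|\ge c\,\frac{1-|f|}{1-|z|}.
$$
Since $|\phi-f|\le C\eps(1-|f|)$, it follows that $|\mu_{\tilde f}|\le C\eps$ on this set.

So $\tilde f\colon\bD\to\bD$ is quasiregular with the stated dilatation. Its boundary values are $h$, so it has degree one and is a homeomorphism. It satisfies $m_a(\tilde f)\le C\eps+x_a$ and is conformal off $\{|\Theta|\le\tau_2\}$. By Proposition \ref{p:level} this set has size at most $C\deg\Theta$, and \eqref{e:Theta} gives (i).

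\smallskip
(ii) For $n=1$ the map $h$ is M\"obius. For $n\ge2$, let $f$ be the Douady--Earle extension of $h$. Let $\eps_0$ be the constant in (i) for a bound on $K(f)$ that depends only on $K$. Let $\Theta$ have simple zeros at the centers of the exceptional disks. We claim that if $\eta=\eta(K,q)$ is small, then $|\mu_f|\le\eps_0$ wherever $|\Theta|>1-\eta$. Granting this, we apply (i) with $\eps=\eps_0$, taking $x_a=1$ for the $O(n)$ disks that meet $\{|\Theta|\le1-\eta\}$ and $x_a=0$ otherwise.

Suppose that the claim fails for a sequence $\eta_j\to0$. After normalization we have $f_j(0)=0$, $|\mu_{f_j}(0)|>\eps_0$ and $|\Theta_j(0)|>1-\eta_j$, and $h_j$ converges uniformly to a homeomorphism $h_\infty$. Compose $A_j$ and $B_j$ with separate automorphisms to obtain $\hat A_j$ and $\hat B_j$ which fix $0$ and have positive derivative there. Since $0\notin Y_{\eta_j}$, these derivatives tend to $1$. Thus $\hat A_j$ tends to the identity locally uniformly, and $\hat B_j$ tends to the identity in $L^2(\bT)$. By \eqref{e:nu} and \eqref{e:qg}, for all $\xi$ outside a set of measure $o(1)$,
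$$
|\hat A_j(h_j(\xi))-\hat A_j(f_j(r\xi))|\le C(1-r)^c,\qquad0<r<1 .
$$
The maps $f_j$ are equicontinuous on $\overline\bD$, so $\hat A_j\circ h_j\to h_\infty$ in measure. But $\hat A_j\circ h_j=T_j\circ\hat B_j$ for some automorphisms $T_j$. Passing to a subsequence that converges almost everywhere and evaluating at three points, we see that $T_j$ converges to an automorphism, which must equal $h_\infty$. Hence $\mu_{f_j}(0)\to0$, a contradiction.
\end{proof}

We next apply this along a sequence of approximating lemniscates.

\begin{proposition}\label{p:iter}
Suppose that $0<q<p$ and $0<S:=\sum\delta_n^p<\infty$. There are integers $n_j=n_0M^j$, with $M\ge2$, and numbers $t_j>0$ such that
\begin{equation}\label{e:sum}
n_0-1+\sum_{j\ge0}n_jt_j^p\le CS,
\end{equation}
and such that for each $j$ the fingerprint $k$ has a $C$-quasiconformal extension $f_j$ with
\begin{equation}\label{e:split}
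m_a(f_j)\le t_j+x_a,\qquad\sum_ax_a^q\le n_jt_j^q
\end{equation}
for some $x_a=x_a(j)\ge0$. Here $M$ and $C$ depend only on $p$, $q$ and an upper bound for $\delta_1$.
\end{proposition}

\begin{proof}
Say that $h$ and $h'$ are {\it $\eps$-close} if $h'=\alpha\circ h\circ\beta$ on $\bT$, where $\alpha$ and $\beta$ are $e^\eps$-quasiconformal self-maps of $\bD$. If $\eps\le1$ and $g$ extends $h$, then $g'=\alpha\circ g\circ\beta$ extends $h'$, and
\begin{equation}\label{e:transfer}
K(g')\le e^{2\eps}K(g),\qquad m_a(g')\le\eps+x_a,\qquad\sum x_a^q\le CM_q(g).
\end{equation}
Here $x_a$ is the essential supremum of $|\mu_g|$ on $\beta(\Delta_a)$. If $\eps>\delta_n$, then $k$ is $\eps$-close to an element of $\cR_n$. To see this, normalize the map $T$ in the definition of $\delta_n$ by $T(\infty)=\infty$, and transfer it to the two disks by the Riemann maps.

Let $\eps_1$ be small, and put
$$
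n_0=\lceil S/\eps_1^p\rceil,\qquad e_j=\delta_{n_j}+2^{-j}(S/n_j)^{1/p}.
$$
Since $\delta_n$ is nonincreasing, so is $e_j$. Whatever the integer $M\ge2$, we have $e_j\le2\eps_12^{-j/p}$ and $\sum n_je_j^p\le C(p)S$. Choose $h_j\in\cR_{n_j}$ which is $e_j$-close to $k$.

The map $h_0$ has an extension with dilatation bounded in terms of $\delta_1$. By Proposition \ref{p:bern}(ii), it has a $K_0$-quasiconformal extension $g_0$ with $M_q(g_0)\le C(n_0-1)$, where $K_0$ does not depend on $\eps_1$ or $M$. The maps $h_j$ and $h_{j+1}$ are $2e_j$-close. So \eqref{e:transfer} and Proposition \ref{p:bern}(i), used with $K=3K_0$, produce successive extensions $g_j$ of $h_j$ with
$$
K(g_{j+1})\le e^{Ce_j}K(g_j),\qquad M_q(g_{j+1})\le C_1\big(M_q(g_j)+n_{j+1}e_j^q\big).
$$
If $\eps_1$ is small, then $K(g_j)\le2K_0$ for all $j$, and the induction continues indefinitely.

The constant $C_1$ does not depend on $M$. Since $q<p$, we can choose $M$ with $C_1M^{q/p-1}\le1/2$. The numbers $y_j=n_j^{q/p-1}M_q(g_j)$ then satisfy
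$$
y_{j+1}\le\tfrac12y_j+C(n_je_j^p)^{q/p},\qquad y_0^{p/q}\le C(n_0-1)\le CS .
$$
Hence $\sum y_j^{p/q}\le CS$. Put $t_j=C\big(e_j+(M_q(g_j)/n_j)^{1/q}\big)$. Then \eqref{e:sum} holds, and \eqref{e:split} follows from \eqref{e:transfer} applied to $h_j$ and $k$.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{t:inverse}$]
If $\delta_1=0$, then $\Gamma$ is a circle, so we assume that $\delta_1>0$.

(i) The hypothesis persists when $p$ is increased. By \eqref{e:gamma}, it is therefore enough to show that $\gamma_m\in L^p(\sigma)$ when $mp>1$. Choose $q\in(1/m,p)$ and apply Proposition \ref{p:iter}. Constants may now depend on $\Gamma$, but not on $j$.

Extend $f_j$ by reflection in $\bT$. Then $\Phi_+\circ f_j$ continues $\Phi_-$ to a $C$-quasiconformal map $\tilde\Phi_j$ of $\hat\bC$. Its Beltrami coefficient is bounded by $t_j+x_a$ on the reflection $\Delta_a^*$ of $\Delta_a$. Since $x_a\to0$ as $|a|\to1$, the limits of the rescaled maps \eqref{e:blow} formed with $\tilde\Phi_j$ have Beltrami coefficients bounded by $t_j$. As $t_j\to0$, compactness shows that $\gamma_1\to0$ at $\bT$. Consequently, for every $\eta>0$,
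\begin{equation}\label{e:dist}
|\Phi_-'(a)/\Phi_-'(z)|\le C_\eta e^{\eta\rho(a,z)}.
\end{equation}

The maps $\tilde\Phi_j$ agree on $\bD$, so they lie in a compact family of quasiconformal maps. They are therefore uniformly bounded and uniformly quasisymmetric on a fixed neighborhood of $\overline\bD$. For $a$ near $\bT$, the Cauchy--Schwarz inequality and Koebe's theorem give
\begin{align*}
\int_{\Delta_a^*}|\db\tilde\Phi_j|\,dxdy&\le Cm_a(f_j)(1-|a|)\big(\operatorname{area}\tilde\Phi_j(\Delta_a^*)\big)^{1/2}\\
&\le Cm_a(f_j)(1-|a|)^2|\Phi_-'(a)| .
\end{align*}
Introduce the kernels
$$
Q_{\alpha,\beta}(z,a)=\frac{(1-|z|)^\alpha(1-|a|)^\beta}{|1-\bar az|^{\alpha+\beta}},\qquad\alpha,\beta>0 .
$$
They are bounded, and $Q_{1,1}$ is comparable to $e^{-\rho(z,a)}$. By the standard estimates \cite[Theorem 1.12]{Zh}, $\sum_aQ_{\alpha,\beta}$ is bounded if $\beta>1$, and $\int Q_{\alpha,\beta}\,d\sigma(z)$ is bounded if $\alpha>1$.

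Apply the Cauchy--Green formula to $\tilde\Phi_j$ on a fixed disk slightly larger than $\bD$, and differentiate $m+1$ times. With \eqref{e:dist}, this gives
$$
\gamma_m(z)\le C(1-|z|)^{m-\eta}+C\sum_aQ_{m-\eta,2-\eta}(z,a)\,(t_j+x_a).
$$
Take $\eta<1/2$ so small that $q(m-2\eta)>1$. Since $Q_{m-\eta,2-\eta}=Q_{\eta,1+\eta}Q_{m-2\eta,1-2\eta}$, we obtain
$$
v(z):=\big(\gamma_m(z)-C(1-|z|)^{m-\eta}\big)_+\le Ct_j+C\sup_aQ_{m-2\eta,1-2\eta}(z,a)\,x_a .
$$
The $q$th power of the supremum has integral at most $C\sum x_a^q\le Cn_jt_j^q$. Hence $\sigma\{v>Ct_j\}\le n_j$ for every $j$. The function $v$ is bounded, so
$$
\int v^pd\sigma\le Cn_0+C\sum_jn_{j+1}t_j^p<\infty .
$$
As $(1-|z|)^{m-\eta}\in L^p(\sigma)$, this proves (i).

\smallskip
(ii) Assume that $S=\sum\delta_n^2<\infty$. By (i), $\Gamma$ is a Weil--Petersson curve. Let $\lambda_1\ge\lambda_2\ge\ldots$ be the singular values of its Grunsky operator, and let $\cD(u)$ be the Dirichlet integral of the harmonic extension of a real function $u$ on $\bT$. We use two known facts (see \cite{Sc}, \cite[Ch.\ 2]{TT} and \cite{Wa}). First,
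$$
I(\Gamma)=-12\sum_n\log(1-\lambda_n^2).
$$
Second, $(1+\lambda_n)/(1-\lambda_n)$ is the $n$th largest eigenvalue, in the minimax sense, of the quadratic form $\cD(u\circ k^{-1})$ with respect to $\cD(u)$.

Apply Proposition \ref{p:iter} with $p=2$ and $q=1$. For harmonic $u$, Dirichlet's principle and the change of variables $f_j$ give
\begin{align*}
\cD(u\circ k^{-1})&\le\int\frac{1+|\mu_{f_j}|}{1-|\mu_{f_j}|}\,|\nabla u|^2d\sigma\\
&\le(1+Ct_j)\cD(u)+C\sum_ax_a\int_{\Delta_a}|\nabla u|^2d\sigma .
\end{align*}
The first inequality shows that $\lambda_1\le1-c$. The form $\int_{\Delta_a}|\nabla u|^2d\sigma$ has finite trace with respect to $\cD$, and by M\"obius invariance this trace does not depend on $a$. The last sum thus has trace at most $Cn_jt_j$, and the minimax principle gives $\lambda_{n_j}\le Ct_j$. By \eqref{e:sum},
$$
I(\Gamma)\le C\sum_n\lambda_n^2\le C\Big(n_0-1+\sum_jn_{j+1}t_j^2\Big)\le CS .\qedhere
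$$
\end{proof}

Combining Theorems \ref{t:direct} and \ref{t:inverse}, we obtain the characterization announced in the introduction.

\begin{corollary}\label{c:main}
For a Jordan curve $\Gamma$ and $0<p<\infty$, the conditions $\sum d_n^p<\infty$, $\sum\delta_n^p<\infty$ and $\log\Phi_-'\in\cB_p$ are equivalent. For $p=2$ they say that $\Gamma$ is a Weil--Petersson curve. On the class of $K$-quasicircles, the quantities $I(\Gamma)$, $\sum d_n^2$ and $\sum\delta_n^2$ are comparable, with constants depending only on $K$.
\end{corollary}

\section{Further remarks}\label{s:remarks}

The coordinates originally proposed in \cite{EKS} were polynomial lemniscates. We show here that they can be exponentially less economical than rational ones, even for very simple shapes. Say that a smooth Jordan curve has {\it reach at least $1$} if at each of its points it is touched by two open disks of radius $1$, one contained in $\Omega_-$ and the other in $\Omega_+$.

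\begin{theorem}\label{t:crowd}
There are absolute constants $c,C>0$ for which the following holds.

\smallskip\noindent
{\rm (i)} If $\Gamma$ has length $\ell$ and reach at least $1$, then $d_n\le C\ell/n$ for all $n\ge C\ell$.

\smallskip\noindent
{\rm (ii)} For every large $\ell$ there is a curve $\Gamma$, of length at most $10\ell$ and reach at least $1$, with the following property. If a $2$-quasiconformal homeomorphism of $\bC$ maps $\Gamma$ onto a polynomial lemniscate of degree $n$, then $n\ge e^{c\ell}$.
\end{theorem}

\begin{proof}
(i) Let $Z$ be the set where $\dist(\Phi_-,\Gamma)\ge1/2$. Off $Z$, let $\Phi^*$ be $\Phi_-$ followed by reflection in $\Gamma$ along the normals. Then $L$ is absolute, and $m_a\le C\dist(\Phi_-(a),\Gamma)$. By Koebe's theorem and a comparison of areas, at most $C\ell/r$ of the points $\Phi_-(a)$ have distance between $r$ and $2r$ from $\Gamma$. Hence $m_a>s$ for at most $C\ell/s$ points $a$, and the sum in Theorem \ref{t:constr} is at most $C\ell/\eps$.

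(ii) Remove from the disk $\{|z|<\ell\}$ the points within distance $2$ of the positive real axis. Smooth the boundary within a bounded distance of the two ends of this channel, to obtain a curve $\Gamma$ of reach at least $1$. Consider the four adjacent segments
$$
E_j=\{x+2i\colon j\ell/10\le x\le(j+1)\ell/10\},\qquad j=1,\ldots,4 .
$$
Each has harmonic measure at least $c$ in $\Omega_-$, seen from $i\ell/2$. Green's function of $\Omega_+$ is positive in the channel and vanishes on its sides and its closed end. By the boundary Harnack principle, the density of the exterior harmonic measure on the sides is comparable to a constant multiple of $e^{\pi x/4}$ for $\ell/10\le x\le9\ell/10$. Thus $\bigcup E_j$ has exterior harmonic measure at most $Ce^{-c\ell}$, and that of $E_2$ is at most $Ce^{-c\ell}$ times that of $E_3$.

Let $T$ be the given map, and let $h$ be the fingerprint of $T(\Gamma)$, with the interior Riemann map sending $0$ to $T(i\ell/2)$. Let $J_j\subset\bT$ correspond to $T(E_j)$ under this Riemann map, and put $J=\bigcup J_j$. The two circle maps induced by $T$ are uniformly quasisymmetric, so
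\begin{equation}\label{e:arcs}
|J_j|\ge c,\qquad|h(J)|\le Ce^{-c\ell},\qquad|h(J_2)|\le Ce^{-c\ell}|h(J_3)| .
\end{equation}
By \cite[Theorem 2.2]{EKS}, $h^n$ is a Blaschke product of degree $n$. Hence $|h'|$ is the average of the Poisson kernels at its zeros. If $n|h(J)|<\pi$, then $J$ has harmonic measure less than $1/2$ from every zero. All zeros then lie at Euclidean distance at least $c$ from $J_2\cup J_3$, so $|h'|$ varies by a bounded factor on this arc. For large $\ell$ this contradicts \eqref{e:arcs}. Therefore $n\ge\pi/|h(J)|$.
\end{proof}

Two remarks conclude the paper.

(i) Theorem \ref{t:constr} is not limited to power rates. For instance, if $\Gamma$ is analytic, we may take for $f$ the analytic continuation of $k$ to an annulus. All but finitely many $m_a$ then vanish, and $d_n$ decays geometrically. The construction is explicit up to the solution of Beltrami equations, but we have not studied it as a numerical method.

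(ii) For $p>1$, G. Jones \cite{JG} showed that $\log\Phi_-'\in\cB_p$ if and only if the singular values $\lambda_n$ of the Grunsky operator are $p$-summable. These numbers are the nonnegative eigenvalues of the double layer potential on $\Gamma$. By Corollary \ref{c:main}, the sequences $\lambda_n$ and $d_n$ of a quasicircle thus belong to the same spaces $\ell^p$, $p>1$. For Hankel operators, the theorem of Adamyan, Arov and Krein identifies singular values with errors of rational approximation term by term. It would be interesting to know whether $d_{Cn}\le C\lambda_n$ holds on $K$-quasicircles with a constant $C=C(K)$. Our arguments do not decide this.

\end{document}
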